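\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathsf H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Rees}{\operatorname{Rees}}
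\newcommand{\st}{\operatorname{st}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Riemann--Hilbert Correspondence for $\R$-constructible Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $\R$-constructible complex of sheaves on a complex manifold is the solution complex of a perfect complex of modules over the differential operators of infinite order, and that this correspondence is an equivalence of categories. On a compact manifold we characterize topologically all solution complexes with finite-dimensional stalks.
\end{abstract}

\section{Introduction}

In \cite{RTT}, Ramadoss, Tang and Tseng attached Hochschild Lefschetz classes to coherent $\cD$-modules, partly with a view to Guillermou's Lefschetz theory for elliptic pairs \cite{G}. Their orbifold classes come from a construction of Bressler, Nest and Tsygan \cite{BNT} whose only input is a perfect complex over a sheaf of algebras. An elliptic pair \cite{SS}, however, consists of a coherent $\cD$-module and an $\R$-constructible complex, and the second member is not given by differential equations. In this paper we show that it always can be, once operators of infinite order are allowed.

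Let $X$ be a complex manifold, and let $\cD_X\subset\cD_X^\infty$ be the sheaves of holomorphic differential operators of finite and of infinite order. For a complex $\cP$ of $\cD_X^\infty$-modules, put
\[
\Sol(\cP):=\RHom_{\cD_X^\infty}(\cP,\cO_X).
\]
By the work of Kashiwara, Kawai and Mebkhout \cite{K,KK,M}, every $\C$-constructible complex $F$ is the solution complex of a holonomic complex $\mathcal N$, and $\cD_X^\infty\otimes_{\cD_X}\mathcal N\cong\RHom(F,\cO_X)$. Operators of finite order produce no other $\R$-constructible complexes, because characteristic varieties are complex analytic. Sato \cite{Sa} discovered that operators of infinite order do: the theta zero-value, whose natural boundary is a real line, is characterized by such a system. This led Sato, Kashiwara and Kawai \cite{SKK2} to the notion of an $\R$-holonomic complex and to a finiteness theorem for its solutions; see also \cite{Kap}. Prosmans and Schneiders \cite{PS} showed that a perfect complex of $\cD_X^\infty$-modules is determined by its solution complex together with its topology, and Scholze \cite{Sch} has developed an analytic Riemann--Hilbert equivalence between much larger categories. To our knowledge, none of these works decides which sheaves are solution complexes of \emph{finite} systems.

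Our main result (Theorem \ref{thm:rh}) is that all $\R$-constructible complexes are. Call a perfect complex $\R$-holonomic if its solution complex is $\R$-constructible. Then there are mutually quasi-inverse equivalences
\[
\Sol:\ D^b_{\R\text{-hol}}(\cD_X^\infty)^{\rm op}\ \rightleftarrows\ D^b_{\R\text{-c}}(\C_X)\ :\RHom(-,\cO_X).
\]
In particular, every $\R$-constructible complex is locally quasi-isomorphic to a finite complex
\[
0\longrightarrow\cO_X^{r_p}\longrightarrow\cO_X^{r_{p+1}}\longrightarrow\cdots\longrightarrow\cO_X^{r_q}\longrightarrow0
\]
of differential operators of infinite order. One consequence is that the hyperfunctions supported in a closed subanalytic set form a finitely presented $\cD_X^\infty$-module, with a number of local generators bounded in terms of the dimension alone (Corollary \ref{cor:hyper}).

The proof makes almost no use of subanalytic geometry, and for compact $X$ it gives a sharp statement (Theorem \ref{thm:compact}). A bounded complex $F$ with finite-dimensional stalks is the solution complex of a perfect complex if and only if $H^*(U;F)\to H^*(K;F)$ has finite rank for every compact subset $K$ of every open set $U$.

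We use Sato's theta operators to present the sheaves of a cubical grid by complexes whose ranks do not depend on the mesh. A general sheaf factors through such a complex if one allows operators that move points by $\eps$. We then let $\eps$ tend to zero by means of an infinite product of elementary matrices. This last step is modelled on Cartan's matrix lemma and on the bounds for generators of coherent sheaves on Stein spaces \cite{FR}. The uniform bound that results is reminiscent of Stafford's theorems on the Weyl algebra \cite{St}.

Section \ref{sec:notation} fixes notation. Section \ref{sec:theta} recovers a perfect complex from its solutions and treats periodic sheaves. Section \ref{sec:rh} states and proves the main theorems.

\section{Basic Notations}\label{sec:notation}

For sheaves we follow \cite{KS}. The manifold $X$ has complex dimension $n\geq1$, and $\Omega_X$ is its sheaf of holomorphic $n$-forms. We write $\delta:X\to X\times X$ for the diagonal, $p_1,p_2$ for the projections, and $\DD$ for Verdier duality. Unmarked tensor products are algebraic and over $\C$. If $K$ is compact, $F(K)$ denotes the sections of $F|_K$.

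A complex $\cP$ of left $\cD_X^\infty$-modules is \emph{perfect} if, for some $N$, it is locally a direct summand in the derived category of a complex of finite free modules in degrees $[-N,N]$. Taking the cone of the complementary projector shows that $\cP\oplus\cP[1]$ is then locally isomorphic to a bounded complex of finite free modules. We use the standard isomorphisms \cite{SKK1}
\begin{equation}\label{eq:standard}
\delta^!\cO_{X\times X}[n]\cong\cD_X^\infty\otimes_{\cO_X}\Omega_X^{-1},\qquad
\Omega_X\otimes^L_{\cD_X}\cD_X^\infty\cong\Omega_X .
\end{equation}
The first respects the two left module structures. The functor $\cP^\star:=\RHom_{\cD_X^\infty}(\cP,\cD_X^\infty\otimes_{\cO_X}\Omega_X^{-1})$ is a contravariant involution of the category of perfect complexes, and
\begin{equation}\label{eq:dual}
\Sol(\cP^\star)\cong\Omega_X\otimes^L_{\cD_X^\infty}\cP .
\end{equation}

An \emph{operator complex} on $X$ is a bounded complex $E$ of sheaves $\cO_X^{r_i}$ whose differentials are matrices over $\cD_X^\infty(X)$. For a complex manifold $Y$, the same matrices define a complex $\widehat E$ on $X\times Y$ with terms $\cO_{X\times Y}^{r_i}$.

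\begin{definition}
A bounded complex $F$ of sheaves on a locally compact Hausdorff space is \emph{tame} if $H^*(U;F)\to H^*(K;F)$ has finite rank whenever $U$ is open and $K\subset U$ is compact.
\end{definition}

$\R$-constructible complexes are tame, since the restriction factors through a compact subanalytic neighborhood of $K$. Direct images under continuous maps that are proper on the support preserve tameness. The next lemma is Wilder's argument (cf.\ \cite[II.17]{B}).

\begin{lemma}\label{lem:wilder}
Suppose that every open neighborhood $U$ of every point contains a compact neighborhood $K$ of that point such that $H^*(U;F)\to H^*(K;F)$ has finite rank. Then $F$ is tame.
\end{lemma}

\begin{proof}
We use ascending induction on the degree $i$. Fix $U$, and call a compact set good if it has a compact neighborhood $K'\subset U$ such that $H^i(U;F)\to H^i(K';F)$ has finite rank. Small compact neighborhoods of points are good, so it suffices to show that a union of two good sets $K_1,K_2$ is good. Choose compact neighborhoods $K_j''$ of $K_j$ in the interior of $K_j'$. A class on $U$ that vanishes on $K_1'$ and on $K_2'$ restricts on $K_1''\cup K_2''$ to the Mayer--Vietoris coboundary of an element in the image of $H^{i-1}(K_1'\cap K_2';F)\to H^{i-1}(K_1''\cap K_2'';F)$. This image is finite-dimensional by induction.
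\end{proof}

Now let $X=\C^n$. Let $B_r$ be the closed polydisc of radius $r\geq0$ about the origin, and put $Z^r:=Z+B_r$ for $Z\subset X$. Let $V$ be open, $P:\cO(X)\to\cO(V)$ linear, and $K\subset V$ compact. Denote by $|P|_{K,s}$ the least $C\in[0,\infty]$ such that
\[
|Pf(z)|\leq C\sup_{z+B_s}|f|\qquad\text{for all }z\in K,\ f\in\cO(X).
\]
We use the same notation for matrices, after fixing a norm on column vectors. The space $\cR^r(V)$ of \emph{operators of radius $r$} consists of those $P$ with $|P|_{K,s}<\infty$ for all $K$ and all $s>r$. For $r<0$ put $\cR^r(V)=0$.

By Taylor expansion and the Cauchy inequalities, the elements of $\cR^r(V)$ are exactly the series $\sum a_\alpha(z)\partial^\alpha$ with $a_\alpha\in\cO(V)$ and $\alpha!\sup_K|a_\alpha|=O(s^{|\alpha|})$ for all $K$ and all $s>r$. Thus $\cR^0=\cD_X^\infty$, the space $\cR^r(V)$ is complete, and operators of finite order are dense in it. An element of $\cR^r(V)$ maps $\cO(W^r)$ to $\cO(W)$ for every open $W\subset V$. Radii add under composition, because
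\begin{equation}\label{eq:submult}
|PQ|_{K,s+t}\leq|P|_{K,s}\,|Q|_{K^s,t}.
\end{equation}

\section{Solution complexes}\label{sec:theta}

\subsection{Reconstruction}

The arguments of this subsection are classical for holonomic modules \cite{KK,M}; see \cite{PS} for a general topological version.

\begin{lemma}\label{lem:kunneth}
Let $E$ be an operator complex on $X$ that is tame as a complex of sheaves. Then $E\boxtimes\cO_Y\to\widehat E$ is a quasi-isomorphism for every complex manifold $Y$.
\end{lemma}

\begin{proof}
We work on stalks, with small polydiscs $U\subset X$ and $W\subset Y$. Let $a_j\in E^i(U)$ be finitely many cocycles and let $f_j\in\cO(W)$ be linearly independent. If $\sum a_jf_j$ is a coboundary on $U\times W$, then evaluation at the points of $W$ shows that each $a_j$ is a coboundary. This proves injectivity on cohomology.

A cocycle $c\in\widehat E^i(U\times W)$ is a holomorphic map from $W$ to the Fr\'echet space $Z$ of cocycles in $E^i(U)$. Let $U'\Subset U$ be a smaller polydisc. By tameness there is a finite-dimensional space $Z_0$ of cocycles on $U'$ such that the Fr\'echet space
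\begin{equation}\label{eq:frechet}
\{(z,e,b)\in Z\times Z_0\times E^{i-1}(U')\ :\ z|_{U'}=e+db\}
\end{equation}
maps onto $Z$. Since $\cO(W)$ is nuclear, $c$ lifts to a holomorphic map into this space. So $c$ is cohomologous on $U'\times W$ to an element of $Z_0\otimes\cO(W)$.
\end{proof}

\begin{lemma}\label{lem:necessary}
If $\cP$ is perfect and the cohomology sheaves of $\Sol(\cP)$ have finite-dimensional stalks, then $\Sol(\cP)$ is tame.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:wilder} the question is local. Replacing $\cP$ by $\cP\oplus\cP[1]$, we may assume that $\Sol(\cP)$ is an operator complex $E$. Let $U$ be a polydisc about $x$, let $Z$ be as above, and let $Z_0$ be a finite-dimensional space of cocycles near $x$ that spans the cohomology of $E_x$ in degree $i$. As $U'$ runs through a countable basis of small polydiscs about $x$, the images of the spaces \eqref{eq:frechet} cover $Z$. By the theorems of Baire and Banach, one of them is all of $Z$. Now apply Lemma \ref{lem:wilder}.
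\end{proof}

For $F\in D^b(\C_X)$ define
\[
\Phi(F):=\delta^!(F\boxtimes\cO_X)[n]\in D^b(\cD_X^\infty),
\]
where $\cD_X^\infty$ acts on the second factor.

\begin{proposition}\label{prop:reconstruct}
There are natural isomorphisms as follows.
\begin{enumerate}
\item $\Omega_X\otimes^L_{\cD_X^\infty}\Phi(F)\cong F$ for $F\in D^b(\C_X)$.
\item $\Phi(\Sol(\cP))\cong\cP^\star$ if $\cP$ is perfect and $\Sol(\cP)$ is tame.
\item $\Phi(\DD F)\cong\RHom(F,\cO_X)[n]$ if $F$ is $\R$-constructible.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:standard} the tensor product may be taken over $\cD_X$. It then commutes with $\delta^!$, since $\Omega_X$ has a finite locally free resolution. As $\Omega_X\otimes^L_{\cD_X}\cO_X\cong\C_X[n]$, the result is $\delta^!(F\boxtimes\C_X)[2n]=\delta^!p_1^!F=F$.

(2) There is a natural morphism of complexes of $p_2^{-1}\cD_X^\infty$-modules
\[
\Sol(\cP)\boxtimes\cO_X\longrightarrow\RHom_{p_1^{-1}\cD_X^\infty}(p_1^{-1}\cP,\cO_{X\times X}).
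\]
It is an isomorphism by Lemma \ref{lem:kunneth}, applied locally to $\Sol(\cP\oplus\cP[1])$. Apply $\delta^![n]$ and use \eqref{eq:standard}.

(3) Apply $\delta^!$ to the isomorphism $\DD F\boxtimes\cO_X\cong\RHom(p_1^{-1}F,p_2^!\cO_X)$ of \cite[Proposition 3.4.4]{KS}.
\end{proof}

What remains is to prove that $\Phi(F)$ is perfect.

\subsection{The theta complex}

The following is a variant of Sato's system \cite{Sa,SKK2}. We need its cohomology on the boundary line too, and we need ranks that do not depend on the multiplicity $m$.

\begin{proposition}\label{prop:theta}
Let $\Pi=\{z\in\C:\re z<0\}$. For every $m\geq1$ there is an operator complex $\cO^2\to\cO^4\to\cO^2$ on $\C$, in degrees $0,1,2$, which is isomorphic in the derived category to $\C_\Pi^m\oplus\C^m_{\C\setminus\Pi}[-1]$.
\end{proposition}

\begin{proof}
Let $\cS(U)$ be the space of holomorphic functions $u(z,w)$ on $U\times\C$ with $\partial_zu=\partial_w^2u$. The formula
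\[
u=\sum_{k\geq0}\Big(\frac{w^{2k}}{(2k)!}f^{(k)}(z)+\frac{w^{2k+1}}{(2k+1)!}g^{(k)}(z)\Big)
\]
identifies the sheaf $\cS$ with $\cO^2$. The operators
\[
(\mathsf au)(z,w)=u(z,w+2\pi i),\qquad(\mathsf bu)(z,w)=e^{z+w}u(z,w+2z)
\]
preserve $\cS$ and commute. Substituting $w=2\pi i$ or $w=2z$ in the series and in its $w$-derivative shows that they are $2\times2$ matrices over $\cD^\infty(\C)$. Our complex is the Koszul complex of $\mathsf a-1$ and $(\mathsf b-1)^m$.

First, $\mathsf a-1$ is an epimorphism of $\cS$. Let $U$ be a disc and $u\in\cS(U)$. Since $H^1(U\times\C^*,\cO)=0$, there is $v\in\cO(U\times\C)$ with $(\mathsf a-1)v=u$. The function $(\partial_z-\partial_w^2)v$ is periodic in $w$; write it as $\sum_{k\in\Z}f_k(z)e^{kw}$. On a disc $U'\Subset U$ with rightmost boundary point $z_+$, put
\[
v_k(z)=\int_{z_+}^ze^{k^2(z-\zeta)}f_k(\zeta)\,d\zeta ,
\]
integrating along the segment. The exponential has modulus at most $1$, so the $v_k$, like the $f_k$, decay faster than every exponential in $|k|$. Hence $v-\sum v_ke^{kw}$ lies in $\cS(U')$, and $\mathsf a-1$ maps it to $u$.

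The Koszul complex is therefore quasi-isomorphic to $(\mathsf b-1)^m:\cS_0\to\cS_0$, where $\cS_0=\ker(\mathsf a-1)$. The stalk of $\cS_0$ at $z_0$ consists of the series
\[
\sum_{k\in\Z}c_ke^{k^2z+kw},\qquad c_k=O(e^{-\lambda k^2})\text{ for some }\lambda>\re z_0 ,
\]
and $\mathsf b$ acts as the shift $k\mapsto k+1$.

If $\re z_0<0$, taking partial sums starting from $k=0$ shows that $\mathsf b-1$ is surjective on the stalk. The kernel of $(\mathsf b-1)^m$ consists of the polynomial sequences of degree $<m$, and these define sections over $\Pi$. If $\re z_0\geq0$, then $\mathsf b-1$ is injective, and taking partial sums from $-\infty$ shows that its image is defined by $\sum c_k=0$. The cokernel of $(\mathsf b-1)^m$ then has as a basis the global sections $(\mathsf b-1)^j1$ with $0\leq j<m$.

Thus the cohomology sheaves are $\C_\Pi^m$ in degree $0$ and $\C^m_{\C\setminus\Pi}$ in degree $1$. The complex splits, because $\operatorname{Ext}^2(\C_{\C\setminus\Pi},\C_\Pi)$ lies between the vanishing groups $H^1(\Pi;\C)$ and $H^2(\C;\C_\Pi)$ in an exact sequence.
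\end{proof}

\subsection{Periodic sheaves}\label{subsec:periodic}

Fix a mesh $h>0$. The \emph{basic subsets} of $\C$ are
\[
\C,\qquad h(\Z+i\Z),\qquad\{\im z\notin h\Z\},\qquad\{\re z\notin h\Z\}.
\]

\begin{lemma}\label{lem:periodic}
Let $S\subset\C^n$ be a product of basic subsets and let $m\geq1$. Up to a shift by at most $n$, the sheaf $\C_S^m$ is a direct summand of an operator complex on $\C^n$ with $\R$-constructible cohomology, in degrees $[0,2n]$ and of total rank at most $16^n$.
\end{lemma}

\begin{proof}
By scaling we may assume $h=1$. Let $n=1$. For the first basic set use $\partial^m:\cO\to\cO$. For the second use multiplication by $\sigma^m$, where $\sigma$ is entire with simple zeros exactly on $\Z+i\Z$. For the third, pull back the complex of Proposition \ref{prop:theta} by the two local biholomorphisms $z\mapsto\pm ie^{\pi z}$ and take the direct sum. The two preimages of $\Pi$ are the sets $\{\pm\sin(\pi\im z)>0\}$, whose disjoint union is the third basic set. For the fourth use $z\mapsto\pm ie^{\pi iz}$.

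For $n>1$ take external products, letting each factor act in its own variable and putting the multiplicity in the first factor. By Lemma \ref{lem:kunneth}, the operator complex so obtained is quasi-isomorphic to the external product of the complexes of sheaves.
\end{proof}

The grid of mesh $h$ decomposes $\C^n=\R^{2n}$ into relatively open cubical cells. These fall into $4^n$ \emph{types}. The union $\Sigma$ of the cells of one type is a product of $2n$ factors $h\Z$ or $\R\setminus h\Z$, and the cells are its connected components.

\begin{lemma}\label{lem:types}
The sheaf $\C_\Sigma^m$ is obtained from the sheaves $\C_S^m$ of Lemma \ref{lem:periodic} by a number of cones and shifts by $\pm1$ that is bounded in terms of $n$.
\end{lemma}

\begin{proof}
It suffices to treat one complex variable, using the exact sequence of an open subset and its closed complement. The lattice is basic. The horizontal lines are the complement in $\C$ of the third basic set, and the horizontal edges are the complement of the lattice in these lines. The vertical edges are obtained in the same way. The open squares are the complement of the vertical edges in the third basic set.
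\end{proof}

\section{The Riemann--Hilbert correspondence}\label{sec:rh}

\subsection{Main theorems}

Let $D^b_{\R\text{-hol}}(\cD_X^\infty)$ be the category of perfect complexes whose solution complex is $\R$-constructible.

\begin{theorem}[Riemann--Hilbert correspondence]\label{thm:rh}
Let $X$ be a complex manifold. For every $F\in D^b_{\R\text{\rm-c}}(\C_X)$, the complex $\RHom(F,\cO_X)$ is perfect over $\cD_X^\infty$, and it is locally isomorphic to a bounded complex of finite free modules. The functor
\[
\Sol:D^b_{\R\text{\rm-hol}}(\cD_X^\infty)^{\rm op}\longrightarrow D^b_{\R\text{\rm-c}}(\C_X)
\]
is an equivalence with quasi-inverse $\RHom(-,\cO_X)$.
\end{theorem}

\begin{theorem}\label{thm:compact}
Let $X$ be a compact complex manifold. Then $\Sol$ is an anti-equivalence from the category of perfect complexes with tame solution complex onto the category of all tame complexes. A bounded complex whose cohomology sheaves have finite-dimensional stalks is the solution complex of a perfect complex if and only if it is tame.
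\end{theorem}

\begin{remark}
$\R$-holonomicity is a microlocal condition, as in \cite{SKK2}: a perfect complex $\cP$ is $\R$-holonomic if and only if the microsupport of $\Sol(\cP)$ lies in a closed conic subanalytic isotropic set. Indeed, that condition means weak $\R$-constructibility \cite[Theorem 8.4.2]{KS}. Restriction between two small concentric balls is then a quasi-isomorphism. For an operator complex it is also a compact map, so the stalks are finite-dimensional by Schwartz's theorem.
\end{remark}

Both theorems are deduced from the following one, whose proof occupies the next three subsections.

\begin{theorem}\label{thm:key}
Let $F$ be a tame complex on $X=\C^n$ with compact support and with cohomology in degrees $[p,q]$.
\begin{enumerate}
\item $\Phi(F)$ is a direct summand of a complex of free $\cD_X^\infty$-modules in degrees $[-N,N]$ and of total rank at most $N$, where $N$ depends only on $n,p,q$.
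\item $\Phi(F)$ is isomorphic to a bounded complex of finite free $\cD_X^\infty$-modules.
\end{enumerate}
\end{theorem}

\subsection{Rees construction}

From now until the end of the proof of Theorem \ref{thm:key}, $X=\C^n$. We refine $\Phi(F)$ to an object that also records the cohomology supported within distance $r$ of the diagonal.

Let $\cA$ be the following $\C$-linear category. Its objects are the pairs $(V,r)$ with $V\subset X$ nonempty, open and convex, and $r\in\R$. Its morphisms are
\[
\cA\big((V,r),(W,s)\big):=\bigcup_{0\leq t\leq s-r,\ W^t\subset V}\cR^t(W),
\]
an empty union being zero. An $\cA$-module is a covariant linear functor from $\cA$ to vector spaces, and $D(\cA)$ is the derived category of $\cA$-modules. For $a\in\R$ put $(T_aM)(V,r)=M(V,r+a)$. For $\eps\geq0$, the identity operator induces a natural morphism $\tau_\eps:M\to T_\eps M$. We say that an identity holds \emph{at level $r$} if it holds after all its terms are mapped to $M(V,r)$.

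The module $\cR:(V,r)\mapsto\cR^r(V)$ is represented by $(X,0)$. Hence the modules $\cR_a:=T_a\cR$ are projective, and
\[
\Hom_{D(\cA)}(\cR_a[-i],M)=H^iM(X,-a).
\]
Sheafifying $V\mapsto M(V,0)$ gives an exact functor $\Lambda:D(\cA)\to D(\cD_X^\infty)$ with $\Lambda(\cR)=\cD_X^\infty$. We call $M$ \emph{complete} if $M(V,r)\to R\varprojlim_{s>r}M(V,s)$ is a quasi-isomorphism for all $(V,r)$. Cones of morphisms between complete objects are complete.

Let $\cK$ be the poset of nonempty compact convex subsets of $X$. For $L\in\cK$, let $\cR^t(L)$ be the space of germs along $L$ of operators of radius $t$. A \emph{system} is a presheaf $\sH(K,L)$ of vector spaces on $\cK\times\cK$, together with maps
\[
P:\sH(K,L')\to\sH(K,L)\qquad\text{for }P\in\cR^t(L),\ L^t\subset L'.
\]
These maps are required to be linear in $P$, independent of $t$, compatible with composition and with restriction in $K$, and equal to restriction when $P=1$. Systems form a category of modules over a small linear category. We need two examples:
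\[
\mathsf O(K,L)=\cO(K\times L),\qquad\sH_F(K,L)=I(K)\otimes\cO(L),
\]
where $I$ is an injective resolution of $F\in D^b(\C_X)$. In both, operators act in the second variable.

For an open set $\Omega\subset X\times X$, write $\lim_\Omega\sH$ for the limit of $\sH(K,L)$ over all $K\times L\subset\Omega$.

\begin{lemma}\label{lem:limits}
\begin{enumerate}
\item An injective system is injective as a presheaf on $\cK\times\cK$.
\item If $J$ is a flabby sheaf of vector spaces on $X\times X$, then $J(\Omega)\to R\lim_\Omega J$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that the left adjoint of the forgetful functor is exact. Its value at $(K,L)$ is the tensor product over $\cK$ of the presheaf in the second variable with the covariant functor $L'\mapsto\bigcup_{L^t\subset L'}\cR^t(L)$. Choose $t_1<\dots<t_k$ and finite-dimensional spaces $E_1\subset\dots\subset E_k$ with $E_j\subset\cR^{t_j}(L)$. They define a subfunctor that is a finite direct sum of functors represented by the sets $L^{t_j}$. The whole functor is the filtered union of these subfunctors, so it is flat.

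(2) Let $\mathcal Q$ be the poset of the products $K\times L\subset\Omega$, and let $\mathcal V$ be the poset of nonempty products of two convex open sets contained in $\Omega$. For $V\in\mathcal V$ we have $J(V)=R\lim_{Q\subset V}J(Q)$, because there is a countable cofinal family of $Q$ with surjective restriction maps. Hence the derived limits over $\mathcal Q$ and over $\mathcal Q\cup\mathcal V$ agree. The members of $\mathcal V$ containing a given member of $\mathcal Q\cup\mathcal V$ form a nonempty directed set, so these limits also agree with the one over $\mathcal V$. The latter is computed by $\Hom(L_\bullet,J)$, where $L_k=\bigoplus_{V_0\subset\dots\subset V_k}\C_{V_0}$. The members of $\mathcal V$ containing a given point form a directed set, so $L_\bullet$ is a resolution of $\C_\Omega$. Finally, $J$ is injective.
\end{proof}

For $\nu\subset\{1,\dots,n\}$ put
\[
\Omega_\nu(V,r)=\{(x,y)\in X\times V:\ |x_i-y_i|>r\text{ for all }i\in\nu\}.
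\]
Let $\Rees^0(\sH)(V,r)$ be the augmented \v Cech complex with the term $\lim_{\Omega_\nu(V,r)}\sH$ in degree $|\nu|-n$. Suppose that $P\in\cR^t(W)$ is a morphism $(V,r)\to(W,s)$. If $K\times L\subset\Omega_\nu(W,s)$, then $K\times L^t\subset\Omega_\nu(V,r)$. So the rule $(Pc)(K,L)=P\,c(K,L^t)$, which does not depend on $t$, makes $\Rees^0(\sH)$ a complex of $\cA$-modules. Applying $\Rees^0$ to injective resolutions gives an exact functor $\Rees$ from the bounded below derived category of systems to $D(\cA)$. We write $\Rees(F):=\Rees(\sH_F)$ and $\sH\langle\eps\rangle(K,L):=\sH(K^\eps,L)$.

\begin{proposition}\label{prop:rees}
\begin{enumerate}
\item $\Rees(\sH)$ is complete.
\item If the restriction morphism $\sH\langle\eps\rangle\to\sH$ is a composite $\sH\langle\eps\rangle\to\sH'\to\sH''\to\sH$ in the derived category, then $\tau_\eps$ on $\Rees(\sH)$ factors through the morphism $T_\eps\Rees(\sH')\to T_\eps\Rees(\sH'')$.
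\item $\Lambda\Rees(F)\cong\Phi(F)$.
\item $\Rees(\mathsf O)\cong\cR$.
\item If $E$ is a tame operator complex, then $\Rees(E)$ is isomorphic to a complex of free $\cR$-modules with the same ranks as $E$ in each degree.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A compact subset of $\Omega_\nu(V,r)$ lies in $\Omega_\nu(V,s)$ for some $s>r$. So $\lim_{\Omega_\nu(V,r)}\sH$ is the inverse limit of the corresponding spaces for $s>r$. If $\sH$ is injective, the transition maps are surjective by Lemma \ref{lem:limits}(1).

(2) If $K\times L\subset\Omega_\nu(V,r+\eps)$, then $K^\eps\times L\subset\Omega_\nu(V,r)$. This gives a natural map $\Rees^0(\sH)\to T_\eps\Rees^0(\sH\langle\eps\rangle)$ whose composite with restriction is $\tau_\eps$. Since $\langle\eps\rangle$ is exact, it induces a map $\Rees(\sH)\to T_\eps\Rees(\sH\langle\eps\rangle)$ with the same property.

(3) Let $J$ be an injective resolution of $I\boxtimes\cO_X$ by $p_2^{-1}\cD_X^\infty$-modules. The map $\sH_F(K,L)\to J(K\times L)$ is a quasi-isomorphism, by the K\"unneth formula for compact sets and Cartan's Theorem B. Let $\mathsf I$ be an injective resolution of $\sH_F$. By Lemma \ref{lem:limits} there are quasi-isomorphisms
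\[
\textstyle\lim_\Omega\mathsf I\to R\lim_\Omega\mathsf I\leftarrow R\lim_\Omega\sH_F\to R\lim_\Omega J\leftarrow J(\Omega).
\]
Computing $R\lim$ by the standard cosimplicial complex makes them functorial in $\Omega$, and $\cD^\infty(V)$-linear when $\Omega\subset X\times V$. The sets $\Omega_{\{i\}}(V,0)$ cover the complement of the diagonal in $X\times V$. Hence $\Rees(F)(V,0)\simeq\Gamma_{\delta(X)}(X\times V;J)[n]$, compatibly with restriction in $V$.

(4) The sets $\Omega_\nu(V,r)$ are Stein. As in (3), $\Rees(\mathsf O)$ is therefore represented by $\Rees^0(\mathsf O)$, the \v Cech complex of the spaces $\cO(\Omega_\nu(V,r))$. For $r<0$ it is acyclic. For $r\geq0$, Laurent expansion in $x-y$ shows that its cohomology is concentrated in degree $0$. There it consists of the series
\[
\sum_\alpha\frac{\alpha!\,a_\alpha(y)}{\prod_i(x_i-y_i)^{\alpha_i+1}}=P_y\Big(\prod_i\frac1{x_i-y_i}\Big),\qquad P=\sum_\alpha a_\alpha\partial^\alpha\in\cR^r(V).
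\]
So the class of the Cauchy kernel defines an isomorphism $\cR\to\Rees(\mathsf O)$.

(5) The maps $\sH_E(K,L)\leftarrow E(K)\otimes\cO(L)\to\widehat E(K\times L)$ are quasi-isomorphisms of complexes of systems, by Theorem B, the K\"unneth formula and Lemma \ref{lem:kunneth}. The terms of the last complex are finite sums of copies of $\mathsf O$. Now use (4) and the projectivity of $\cR$.
\end{proof}

\subsection{A finiteness criterion}

\begin{definition}
A complex of $\cA$-modules is \emph{$(N,\eps)$-free} if it lies in degrees $[-N,N]$ and its terms are direct sums of modules $\cR_a$ with $0\leq a\leq\eps$, with at most $N$ summands altogether. A morphism in $D(\cA)$ is \emph{$(N,\eps)$-small} if it factors through such a complex. An object $M$ is \emph{$N$-approximable} if $\tau_\eps:M\to T_\eps M$ is $(N,\eps)$-small for every $\eps>0$.
\end{definition}

The point of the definition is that $N$ does not depend on $\eps$.

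\begin{proposition}\label{prop:criterion}
A complete $N$-approximable object is a direct summand of an $(N',0)$-free complex, where $N'$ depends only on $N$.
\end{proposition}

The proof needs three lemmas.

\begin{lemma}\label{lem:extension}
Let $M_j'\to M_j\to M_j''$ be distinguished triangles for $j=0,1,2$, with morphisms of triangles from the $j$-th to the $(j+1)$-st. If $M_0''\to M_1''$ is $(N'',\eps)$-small and $M_1'\to M_2'$ is $(N',\eps)$-small, then $M_0\to M_2$ is $(N'+N'',\eps)$-small.
\end{lemma}

\begin{proof}
Let the two morphisms factor through free complexes $C''$ and $C'$. The homotopy pullback $E$ of $M_1\to M_1''\leftarrow C''$ is an extension of $C''$ by $M_1'$ (see \cite[\S1.4]{N}), and $M_0\to M_1$ lifts to $E$. The homotopy pushout $C$ of $E\leftarrow M_1'\to C'$ is an extension of $C''$ by $C'$. The composite $E\to M_1\to M_2$ extends to $C$, because its restriction to $M_1'$ factors through $C'$. Since $C''$ is a bounded complex of projectives, $C$ is isomorphic to the cone of a chain map $C''[-1]\to C'$, which is $(N'+N'',\eps)$-free.
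\end{proof}

Put $\eps_k=2^{-k}$ for $k\geq1$.

\begin{lemma}\label{lem:cartan}
Let $P_k,Q_k$ be $N\times N$ matrices over $\cR^{2\eps_k}(X)$, and put
\[
g_k=\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}1&-Q_k\\0&1\end{pmatrix}\begin{pmatrix}1&0\\P_k&1\end{pmatrix}.
\]
There are invertible matrices $G_k$ such that $G_k$ and $G_k^{-1}$ have entries in $\cR^{18\eps_k}(X)$ and $G_k=G_{k+1}g_k$.
\end{lemma}

\begin{proof}
Replacing $P_k$ and $Q_k$ by partial sums of their series gives a matrix $\tilde g_k$ that is invertible over $\cD_X(X)$. Starting from $\gamma_1=1$, define
\[
\gamma_{k+1}=\gamma_k\tilde g_k^{-1},\qquad c_k=\gamma_{k+1}g_k\gamma_k^{-1}=\gamma_k(\tilde g_k^{-1}g_k)\gamma_k^{-1}.
\]
The matrices $\gamma_k^{\pm1}$ have finite order, and $c_k^{\pm1}$ have radius $8\eps_k$. Once $\gamma_k$ is fixed, \eqref{eq:submult} allows us to take the partial sums so long that
\[
|c_k^{\pm1}-1|_{B_k,9\eps_k}\leq2^{-k}.
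\]
We have $\sum_{j\geq k}9\eps_j=18\eps_k$, and every compact set lies in $B_j$ for large $j$. By \eqref{eq:submult}, the products $c_l\cdots c_{k+1}c_k$ and their inverses therefore converge, as $l\to\infty$, in every seminorm $|\cdot|_{K,18\eps_k}$. The limits $C_k^{\pm1}$ satisfy $C_k=C_{k+1}c_k$. Put $G_k=C_k\gamma_k$.
\end{proof}

Call an $\cA$-module \emph{negligible} if $\tau_\eps$ vanishes on it for every $\eps>0$. We use the same word for families of vector spaces indexed by the ordered set $\R$. Negligibility passes to subobjects, quotients and extensions. Induction on the number of terms of $C$ gives the following.

\begin{quote}
$(*)$ Let $C$ be a bounded complex of finite sums of modules $\cR_a$. If $H^iQ$ is negligible in every degree $i$ with $C^i\neq0$, then $\tau_\eta\circ\phi=0$ for every morphism $\phi:C\to Q$ and every $\eta>0$.
\end{quote}

\begin{lemma}\label{lem:generation}
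Let $Q$ be complete and $N$-approximable, and suppose that $H^iQ$ is negligible for $i>b$. Then there is a morphism $\cR^{2N}\to H^bQ$ with negligible cokernel.
\end{lemma}

\begin{proof}
Put $H=H^bQ$. Factor $\tau_{\eps/2}$ through an $(N,\eps/2)$-free complex $C$. By $(*)$, the composite $C^{>b}\to C\to T_\eps Q$ vanishes, so $\tau_\eps$ factors through the quotient complex $C^{\leq b}$. Hence the image of $\tau_\eps:H\to T_\eps H$ lies in the image of a morphism $C^b\to T_\eps H$. Moving the images of the generators of $C^b$ to level $\eps$, we obtain a column $u\in H(X,\eps)^N$ with the following property:
\begin{equation}\label{eq:generate}
\text{every }x\in H(V,r)\text{ equals }Pu\text{ at level }r+2\eps,\text{ for some row }P\text{ over }\cR^{r+\eps}(V).
\end{equation}

Let $u_k$ be such a column for $\eps=\eps_k$. Apply \eqref{eq:generate} with $V=X$ to the entries of $u_{k+1}$ and of $u_k$. We get matrices $P_k,Q_k$ over $\cR^{2\eps_k}(X)$ such that $u_{k+1}=P_ku_k$ and $u_k=Q_ku_{k+1}$ at level $3\eps_k$. Let $v_k$ be the column $(u_k,0)$ of length $2N$, and let $g_k,G_k$ be as in Lemma \ref{lem:cartan}. The three factors of $g_k$ act by
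\[
(u_k,0)\mapsto(u_k,u_{k+1})\mapsto(0,u_{k+1})\mapsto(u_{k+1},0),
\]
so $g_kv_k=v_{k+1}$ at level $5\eps_k$. Since $G_k=G_{k+1}g_k$, the columns
\[
G_kv_k\in H(X,19\eps_k)^{2N}
\]
are compatible under the transition maps. By completeness and the Milnor exact sequence, they come from a single column $w\in H(X,0)^{2N}$.

We have $v_k=G_k^{-1}w$ at level $37\eps_k$. By \eqref{eq:generate}, every $x\in H(V,r)$ therefore lies in the image of $w:\cR^{2N}\to H$ at level $r+38\eps_k$. This holds for all $k$, so the cokernel of $w$ is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Let $M$ be the given object. Then $H^iM$ is negligible for $i>N$. Suppose that $Q$, $b$ and $w$ are as in Lemma \ref{lem:generation}, with approximation constant $N_1$, and let $Q'$ be the cone of $w:\cR^{2N_1}[-b]\to Q$. Then $H^iQ'$ is negligible for $i\geq b$. The object $Q'$ is complete, because $\cR$ is complete by Proposition \ref{prop:rees}(1),(4). It is $(3N_1+|b|+1)$-approximable, by Lemma \ref{lem:extension} applied to the identity followed by $\tau_\eps$.

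Start from $M$ and perform this step for $b=N,N-1,\dots,-N-1$. We obtain a triangle $C_\infty\to M\to Q$ in which $C_\infty$ is $(N',0)$-free, $Q$ is complete, and $H^iQ$ is negligible for $i\geq-N-1$. The number $N'$ depends only on $N$.

Let $j\in\{0,-1\}$ and $\phi:M\to T_rQ[j]$. The morphism $\tau_\eps\circ\phi=T_\eps\phi\circ\tau_\eps$ factors through a free complex in degrees $[-N,N]$. By $(*)$ it is killed by every $\tau_\eta$. Hence the transition maps of the towers $\Hom(M,T_{\eps_k}Q[j])$ vanish. Since $Q$ is the homotopy limit of the $T_{\eps_k}Q$, the Milnor sequence gives $\Hom(M,Q)=0$. Thus $C_\infty\to M$ has a section.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

By Proposition \ref{prop:rees}(3), it suffices to prove both assertions for $\Rees(F)$ in $D(\cA)$. For (1), by Propositions \ref{prop:rees}(1) and \ref{prop:criterion}, we must show that $\Rees(F)$ is approximable with a constant depending only on $n,p,q$. Fix $\eps>0$, and use the grid of mesh $h=\eps/4$.

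\emph{Step 1: one type of cell.} Combine Lemmas \ref{lem:periodic} and \ref{lem:types}, Proposition \ref{prop:rees}(5), and Lemma \ref{lem:extension} for identity morphisms. They show that the identity of $\Rees(\C_\Sigma^m)$ is $(N_0,0)$-small for each type $\Sigma$. Here $N_0$ depends only on $n$, and not on $h$ or $m$.

\emph{Step 2: cubical approximation.} Let $I$ be an injective resolution of $F$, and let $\st(\sigma)$ be the open star of a cell $\sigma$. For $t\geq0$, let $F_t$ be the complex of sheaves that is constant on each cell $\sigma$ with stalk $I(\st(\sigma)^t)$, the generization maps being restrictions. There are natural maps $F_t\to F_s$ for $t\geq s$, and $F_0\to I$.

If $\sigma$ meets $K\in\cK$, then $\st(\sigma)^h\subset K^{4h}=K^\eps$. A section of $I$ over $K^\eps$ therefore determines a section of $F_h$ over $K$. The resulting composite
\[
I(K^\eps)\longrightarrow F_h(K)\longrightarrow F_0(K)\longrightarrow I(K)
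\]
is the restriction map. Thus $\sH_F\langle\eps\rangle\to\sH_F$ factors through $\sH_{F_h}\to\sH_{F_0}$. By Proposition \ref{prop:rees}(2), it remains to show that $\Rees(F_h)\to\Rees(F_0)$ is $(N,0)$-small, with $N$ depending only on $n,p,q$.

\emph{Step 3: bounded size.} Let $t>s\geq0$. On the union $\Sigma$ of the cells of one type,
\[
(F_t)_\Sigma=\bigoplus_{\sigma\subset\Sigma}\C_\sigma\otimes I(\st(\sigma)^t).
\]
The groups $H^i(\st(\sigma)^t;F)$ vanish for $i\notin[p,q+2n]$. They vanish for all but finitely many $\sigma$, since $F$ has compact support. By tameness, the maps $H^i(\st(\sigma)^t;F)\to H^i(\st(\sigma)^s;F)$ have finite rank. Complexes of vector spaces split, so for some $m$ the morphism $(F_t)_\Sigma\to(F_s)_\Sigma$ factors in the derived category through
\[
\bigoplus_{i=p}^{q+2n}\C_\Sigma^m[-i].
\]
By Step 1, its image under $\Rees$ is $(N_1,0)$-small, with $N_1$ depending only on $n,p,q$.

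Order the types $\Sigma_1,\dots,\Sigma_{4^n}$ by increasing dimension, so that each $X_j=\Sigma_1\cup\dots\cup\Sigma_j$ is closed. We claim that $\Rees((F_t)_{X_j})\to\Rees((F_s)_{X_j})$ is $(jN_1,0)$-small for all $t>s\geq0$. This follows by induction on $j$: choose $t>t'>s$ and apply Lemma \ref{lem:extension} to the triangles
\[
(F_r)_{\Sigma_j}\longrightarrow(F_r)_{X_j}\longrightarrow(F_r)_{X_{j-1}},\qquad r=t,t',s.
\]
The case $j=4^n$ completes the proof of (1).

\emph{Step 4: freeness.} Let $\mathcal T\subset D(\cA)$ be the triangulated subcategory of objects isomorphic to bounded complexes of finite sums of copies of $\cR$. Let $\overline{\mathcal T}$ be its closure under direct summands. By Thomason's theorem \cite[Theorem 2.1]{T}, an object of $\overline{\mathcal T}$ lies in $\mathcal T$ if and only if its class in $K_0(\overline{\mathcal T})$ comes from $K_0(\mathcal T)$. We compute the class of $\Rees(F)$ by an Eilenberg swindle.

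Let $\mu:X\times[0,1]\to X$ be the map $(x,t)\mapsto tx$. For a tame sheaf $W$ on $[0,1]$, the complex $F\boxtimes W$ is tame by the K\"unneth formula and Lemma \ref{lem:wilder}. So by the part already proved we may put
\[
c(W):=[\Rees(R\mu_*(F\boxtimes W))]\in K_0(\overline{\mathcal T}).
\]
This is additive in short exact sequences of tame sheaves. Take
\[
W=\bigoplus_{k\geq0}\ \bigoplus_{0\leq j<2^k}\C_{[j2^{-k},(j+1)2^{-k})}.
\]
The cohomology of a summand $\C_{[a,b)}$ on a compact interval is one-dimensional if the right endpoint of that interval lies in $[a,b)$, and zero otherwise. Cohomology on compact sets commutes with direct sums. Hence restriction from a compact interval to one in its interior, relative to $[0,1]$, kills all but finitely many summands. By Lemma \ref{lem:wilder}, $W$ is tame.

Cutting each interval into its left and right halves gives
\[
0\to W'\to W\to W''\to0,\qquad W\cong\C_{[0,1)}\oplus W'\oplus W''.
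\]
Therefore $c(\C_{[0,1)})=0$, and by symmetry $c(\C_{(0,1]})=0$. It follows that
\[
[\Rees(F)]=c(\C_{\{1\}})=c(\C_{[0,1]})=c(\C_{\{0\}})=\chi(X;F)\,[\Rees(\C_{\{0\}})],
\]
where the last $\C_{\{0\}}$ is the skyscraper sheaf at the origin of $X$. Up to a shift, this sheaf is the Koszul complex of $z_1,\dots,z_n$, which is a tame operator complex. By Proposition \ref{prop:rees}(5), the class comes from $K_0(\mathcal T)$. This proves (2).\qed

\subsection{Proof of Theorems \ref{thm:rh} and \ref{thm:compact}}

We first check that $\Phi(F)$ is perfect in both situations. The functor $\Phi$ commutes with restriction to open sets.

If $F$ is $\R$-constructible, then near any point it agrees with its cut-off by a closed coordinate ball. The cut-off is a tame complex on $\C^n$ with compact support. By Theorem \ref{thm:key}, $\Phi(F)$ is perfect and is locally a bounded complex of finite free modules.

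Now let $X$ be compact and $F$ tame. Choose coordinates $z$ centered at a given point and defined for $|z|<3$. Choose a continuous function $\rho$ supported in $\{|z|\leq2\}$ and equal to $1$ on $\{|z|\leq1\}$. Let $f:X\to\C^n$ be $\rho z$, extended by zero. If $U$ is the open ball of radius $1/2$ in $\C^n$, then $z^{-1}(U)$ is open and closed in $f^{-1}(U)$. Hence $F|_{z^{-1}(U)}$ is a direct summand of $(Rf_*F)|_U$. The complex $Rf_*F$ is tame with compact support, so $\Phi(F)$ is again perfect.

In both situations, Proposition \ref{prop:reconstruct}(1),(2) and \eqref{eq:dual} give natural isomorphisms
\[
\Sol(\Phi(F)^\star)\cong F,\qquad\Phi(\Sol(\cP))^\star\cong\cP .
\]
Thus $\Sol$ is an anti-equivalence with quasi-inverse $F\mapsto\Phi(F)^\star$. Together with Lemma \ref{lem:necessary}, this proves Theorem \ref{thm:compact}.

For $\R$-constructible $F$, put $\mathcal M(F)=\RHom(F,\cO_X)$. By Proposition \ref{prop:reconstruct}(3), $\mathcal M(F)\cong\Phi(\DD F)[-n]$. So $\mathcal M(F)$ is perfect and is locally a bounded complex of finite free modules. Moreover $\mathcal M$ is fully faithful, since $\Phi$ and $\DD$ are. The same holds on each open subset $U$, and $\mathcal M(\C_U)=\cO_U$. Hence
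\[
H^j(U;F)=\Hom(\C_U,F|_U[j])\longrightarrow\Hom_{\cD_U^\infty}(\mathcal M(F)|_U,\cO_U[j])=H^j(U;\Sol(\mathcal M(F)))
\]
is bijective for all $U$ and $j$. The canonical morphism $F\to\Sol(\mathcal M(F))$ is therefore an isomorphism, and $\mathcal M$ is also a quasi-inverse of $\Sol$. This proves Theorem \ref{thm:rh}.\qed

\subsection{Hyperfunctions and elliptic pairs}

\begin{corollary}\label{cor:hyper}
For each $n$ there is a number $N(n)$ such that the following $\cD_X^\infty$-modules are locally finitely presented, with at most $N(n)$ generators, on every complex manifold $X$ of dimension $n$:
\begin{enumerate}
\item the sheaf of hyperfunctions supported in a closed subanalytic subset $Z$ of a real analytic manifold with complexification $X$;
\item the sheaf $j_*\cO_U$, where $j:U\hookrightarrow X$ is a Stein subanalytic open subset.
\end{enumerate}
\end{corollary}

\begin{proof}
Locally these modules are $\Phi(\DD\C_Z)$ and $\Phi(\DD\C_U)[-n]$. Both $\DD\C_Z$ and $\DD\C_U$ lie in degrees $[-2n,0]$. By Theorem \ref{thm:key}(1), such a module $\mathcal B$ is locally a direct summand of a free complex $C$ whose total rank is bounded in terms of $n$. The morphism $C^{>0}\to\mathcal B$ vanishes locally, so the identity of $\mathcal B$ factors locally through $C^{\leq0}$. Taking $H^0$ exhibits $\mathcal B$ as a direct summand of the cokernel of $C^{-1}\to C^0$.
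\end{proof}

\begin{remark}
Let $(\mathcal N,F)$ be an elliptic pair \cite{SS}. Its complex of solutions is
\[
R\Hom_{\cD_X}\big(\mathcal N,\RHom(F,\cO_X)\big)\cong R\Hom_{\cD_X^\infty}\big(\cD_X^\infty\otimes^L_{\cD_X}\mathcal N,\ \RHom(F,\cO_X)\big).
\]
By Theorem \ref{thm:rh}, both arguments on the right are perfect. The index of the pair is thus the Euler form of two perfect complexes over a single sheaf of algebras.

If a finite group $\Gamma$ acts on $X$ and $F$ is equivariant, then $\RHom(F,\cO_X)$ is also perfect over the sheaf $\cD_X^\infty\rtimes\Gamma$ on $X/\Gamma$. Indeed, averaging makes it a direct summand of the complex induced from its underlying $\cD_X^\infty$-complex. The orbifold Hochschild and cyclic classes of \cite{BNT} and \cite[\S3.3]{RTT} are therefore defined for both members of an equivariant elliptic pair by the same construction. We do not compute these classes here.
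\end{remark}

\end{document}
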